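\documentclass[10pt,twoside,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\1{\mathds 1}
\renewcommand\phi{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\alp{\boldsymbol\alpha}
\newcommand\nuc{\mathfrak n}
\newcommand\cC{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bf The ionization conjecture in Dirac-Fock theory.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the ionization conjecture for the Dirac-Fock (DF) model, with its exchange term, in the whole subcritical range $\alpha Z\leq\kappa<1$. An atom binds at most $Z+C$ electrons and a molecule with $K$ nuclei at most $Z+CK$, where $C$ depends only on $\kappa$. For an arbitrary nuclear distribution, the excess charge is bounded by $C$ times the capacity of a neighborhood of the nuclei. We also bound the binding energy of the last electron, and we show that the outer radii of heavy atoms obey the Thomas-Fermi law with the nonrelativistic constant. The results hold for solutions of the self-consistent equation, in particular for the ground states defined by S\'er\'e. The main step is a pointwise inequality between the density and the screened potential, obtained from a maximum principle without any comparison of energies.
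\end{abstract}

\section{Introduction.}

No nucleus of charge $Z$ is observed to hold more than one or two electrons in excess of $Z$. The {\it ionization conjecture} is a mathematical form of this fact: the excess charge, the ionization energy and the radius of an atom should stay bounded as $Z\to\infty$ (see the survey \cite{Nam}). For the Schr\"odinger equation, Lieb \cite{Lieb} proved that $K$ nuclei bind fewer than $2Z+K$ electrons, and the excess charge of atoms was bounded by a power $Z^a$, $a<1$, in \cite{FS,SSS}. A uniform bound was found by Benguria and Lieb \cite{BL} in Thomas-Fermi-von Weizs\"acker theory. Solovej proved the conjecture for atoms in the reduced and in the full Hartree-Fock theories \cite{Sol91,Sol03}. Related density functionals are treated in \cite{FNV,CW,Wu}. The recent preprints \cite{OA} deal with the nonrelativistic many-body Hamiltonian and give the bound $Z+CK$.\medskip

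However, a nonrelativistic description is not valid for large $Z$. Dall'Acqua and Solovej \cite{DS} extended the Hartree-Fock result to atoms with kinetic energy $\sqrt{1-\Delta}$, for $\alpha Z\leq\kappa<2/\pi$, and Benguria and Siedentop \cite{BS} recently treated a relativistic density functional. The mean-field model that is actually used for heavy elements is the Dirac-Fock model. To our knowledge, no bound on its excess charge was known, not even an analogue of Lieb's. In this paper we prove the conjecture for this model.\medskip

We work in atomic units, so the speed of light is $c=1/\alpha$. The free Dirac operator on $\mathcal H=L^2(\R^3,\C^4)$ is
$$D=-ic\,\alp\cdot\nabla+c^2\beta=\begin{pmatrix}c^2&-ic\,\boldsymbol\sigma\cdot\nabla\\-ic\,\boldsymbol\sigma\cdot\nabla&-c^2\end{pmatrix},\qquad D^2=-c^2\Delta+c^4,$$
where $\boldsymbol\sigma$ is the vector of Pauli matrices. The nuclei are described by a positive measure $\nuc$ with compact support $S$ and total mass $0<Z<c$. We put $V=\nuc*|x|^{-1}$, $d(x)={\rm dist}(x,S)$ and
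$$\cC:={\rm cap}\,\{x\in\R^3:\ d(x)\leq1\}\,.$$
The Newtonian capacity is normalized so that a ball of radius $R$ has capacity $R$. Thus $\cC\geq1$. Moreover $\cC\leq K$ for $K$ point nuclei, and $\cC\leq1+R$ if $S$ lies in a ball of radius $R$.\medskip

Following \cite{Sere}, let $X$ be the space of self-adjoint operators $\gamma$ such that $\|\gamma\|_X:=\tr\big||D|^{1/2}\gamma|D|^{1/2}\big|$ is finite, and let $\Gamma_{\leq q}=\{\gamma\in X:\,0\leq\gamma\leq1,\ \tr\gamma\leq q\}$. We denote by $\rho_\gamma$ the density of $\gamma$ and by $K_\gamma$ the operator of kernel $\gamma(x,y)/|x-y|$, and we set
$$U_\gamma=\rho_\gamma*|x|^{-1},\qquad W_\gamma=U_\gamma-K_\gamma\,,\qquad D_\gamma=D-V+W_\gamma\,.$$
For $\gamma\in\Gamma_{\leq q}$ the function $U_\gamma$ is continuous and vanishes at infinity, and $0\leq W_\gamma\leq U_\gamma$. The mean-field operator $D_\gamma$ has a unique self-adjoint realization whose domain lies between $H^1$ and $H^{1/2}$. Its essential spectrum is $\R\setminus(-c^2,c^2)$ (see \cite[Theorem 1]{ELS}; $W_\gamma$ is bounded and relatively compact).\medskip

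The DF energy
$$\mathcal E(\gamma)=\tr\big((D-V-c^2)\gamma\big)+\tfrac12\tr(W_\gamma\gamma)$$
is unbounded from below. Critical points were constructed by Esteban and S\'er\'e \cite{ES1} and by Paturel \cite{P}, and ground states were identified in perturbative regimes in \cite{ES2,HS}. S\'er\'e \cite{Sere} studied the problem
$$E_q=\inf_{\gamma\in\Gamma^+_{\leq q}}\mathcal E(\gamma)\,,\qquad\Gamma^+_{\leq q}=\{\gamma\in\Gamma_{\leq q}:\ \1_{\R_+}(D_\gamma)\gamma=\gamma\}\,,$$
and called a minimizer of trace $q$ a {\it ground state of particle number $q$}. Under a smallness condition, which holds when $\max(Z,q)\leq c/7$, he proved that minimizers exist, that they solve equation \eqref{scf} below, and that their trace is $q$ if $q\leq Z$ \cite[Theorem 1.2]{Sere}. The question of binding for $q>Z$ was left open. The Scott correction for this problem, without exchange, is due to Fournais, Lewin and Triay \cite{FLT}.

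\begin{definition}
An operator $\gamma\in X$ is an Aufbau solution with Fermi level $\mu\in(0,c^2]$ if
\begin{equation}\label{scf}
\gamma=\1_{(0,\mu)}(D_\gamma)+\delta\quad\hbox{with}\quad0\leq\delta\leq\1_{\{\mu\}}(D_\gamma)\,,\quad\delta\neq0\,.
\end{equation}
Its particle number is $N=\tr\gamma$ and its screened potential is $\phi=V-U_\gamma$.
\end{definition}

The condition $\delta\neq0$ is only a normalization for nonzero solutions: it makes $\mu$ the highest occupied level. Our main result is the following.

\begin{thm}[Excess charge and Fermi level]\label{main}
For every $\kappa<1$ there are positive constants $\nu$ and $C$, depending only on $\kappa$, with the following property. If $Z\leq\kappa c$, then every Aufbau solution with $N\leq\max(c,\nu c^{3/2})$ satisfies
\begin{equation}\label{excess}
N\leq Z+C\,\cC
\end{equation}
and
\begin{equation}\label{fermi}
c^2-\mu\leq C\big(1+(Z-N)_+\big)^2.
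\end{equation}
In particular $N\leq Z+CK$ for $K$ point nuclei, whatever their charges and positions.
\end{thm}

The number $c^2-\mu$ is the ionization energy in the sense of Koopmans. By \eqref{fermi} it is uniformly bounded for neutral molecules. Our second result says that the outer part of a heavy atom is asymptotically independent of both $Z$ and $\alpha Z$.

\begin{thm}[Size of atoms]\label{radius}
Fix $\kappa<1$. Consider a sequence $(c_n,\nuc_n,\gamma_n)$ satisfying the assumptions of Theorem \ref{main}, with $N_n\geq Z_n$ and $\nuc_n$ supported in $\{|x|\leq Z_n^{-1/3}\}$. If $r_n\to0$ and $Z_nr_n^3\to\infty$, then
$$r_n^4\,\phi_n(r_nx)\to\frac{81\pi^2}{8|x|^4}\ \hbox{ locally uniformly on }\R^3\setminus\{0\}\,,\qquad r_n^3\int_{|x|>r_n}\rho_{\gamma_n}\to\frac{81\pi^2}2\,.$$
So, if $m_n\to\infty$ and $m_n/Z_n\to0$, the radius outside which $m_n$ electrons remain is equivalent to $(81\pi^2/2)^{1/3}\,m_n^{-1/3}$.
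\end{thm}

For the minimization problem $E_q$ we obtain:

\begin{thm}[Ground states]\label{ground}
Let $\kappa<1$. There is a constant $C$ depending only on $\kappa$ such that, when $\max(Z,q)\leq\kappa c$:\smallskip

$\bullet$ If $c\geq C$, every nonzero minimizer for $E_q$ is an Aufbau solution.\smallskip

$\bullet$ For any $c$, every minimizer has trace at most $Z+C\,\cC$. So there is no ground state of particle number $q>Z+C\,\cC$.\smallskip

$\bullet$ If $Z\leq c/7$, then $E_q$ is constant for $Z+C\,\cC\leq q\leq c/7$, and
$$E_{Z-m}-E_Z\leq C\,m(1+m)^2\quad\hbox{for }0<m<Z\,.$$
\end{thm}

\begin{remark}
As in \cite{Sol03,DS}, the content of these theorems is their uniformity in $Z$ and $\alpha$. We do not compute the constants, so we get no numerical bound at $\alpha\approx1/137$. We prove no new existence result, and the last item of Theorem \ref{ground} is limited to a range where \cite{Sere} provides minimizers. The a priori restriction on $N$ allows values much larger than $Z$. It serves to prevent the repulsion of the electrons from reaching the size $c^2$, at which it could lift states of the Dirac sea into the interval $(0,\mu)$.
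\end{remark}

\begin{remark}
For $\kappa<2/(\pi/2+2/\pi)\approx0.906$, the proofs rely only on published results. To reach every $\kappa<1$ we use, in Lemma \ref{coercive}, an inequality from the recent preprint \cite{AQ} of Ammari and Qiu.
\end{remark}

The method of \cite{Sol03,DS} compares the energy with that of Thomas-Fermi problems on a sequence of scales. It is hard to adapt to DF, since cutting off a state destroys the nonlinear constraint defining $\Gamma^+_{\leq q}$. We use only the equation. Its square gives a localization formula of Klein-Gordon type in which no spectral projector appears. From this formula we derive the inequality
\begin{equation}\label{TFintro}
\rho_\gamma^{2/3}\leq C(\phi+C)\quad\hbox{on }\R^3,
\end{equation}
where $\rho_\gamma$ and $\phi$ are averaged over the Compton length $1/c$. The idea of comparing a power of the density with the potential through a maximum principle comes from density functional theory \cite{BL,BS}. Here there is no closed equation for the density, and we replace it by a Harnack estimate and the Pauli principle. By \eqref{TFintro}, $\phi$ is bounded from below by a constant, so the molecule behaves like a conductor held at a bounded voltage. It then remains to count the distant electrons. We do this with a version of the multiplier argument of Benguria and Lieb (see \cite{Lieb}), in which a capacitary estimate replaces the triangle inequality.\medskip

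Section \ref{sec:TF} is devoted to \eqref{TFintro} and \eqref{fermi}. Theorems \ref{main}, \ref{radius} and \ref{ground} are proved in Sections \ref{sec:excess}, \ref{sec:radius} and \ref{sec:ground}, respectively.

\section{The Thomas-Fermi inequality.}\label{sec:TF}

We write $B(x,r)$ for open balls, $a_\pm=\max(\pm a,0)$, $\rho(E)=\int_E\rho$ and $|p|=\sqrt{-\Delta}$. The Schatten norms are denoted by $\|\cdot\|_{\sigma_s}$. We often use the inequalities of Hardy, $|x|^{-2}\leq4|p|^2$, and of Kato, $|x|^{-1}\leq\frac\pi2|p|$. We also need the inequalities of Daubechies and Lieb-Thirring \cite[Chapter 4]{LS}: $\tr(|p|^s\gamma)\geq C^{-1}\int\rho_\gamma^{1+s/3}$ for $0\leq\gamma\leq1$ and $s=1,2$. With H\"older's inequality they give
\begin{equation}\label{LT}
\Big(\int\chi^2\rho_\gamma\Big)^{1+s/3}\leq C\,r^s\,\tr(|p|^s\chi\gamma\chi)
\end{equation}
when $0\leq\chi\leq1$ and $\chi$ vanishes outside a ball of radius $2r$.

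\subsection{Two abstract lemmas.}

The first lemma is an estimate of Harnack type.

\begin{lemma}\label{harnack}
There is a universal $\delta_0\in(0,1]$ with the following property. Let $w,f,g$ be smooth nonnegative functions on $\R^3$ such that $\Delta w=4\pi(f-g)$ and $f\leq Bw^{3/2}$. Let $L>0$ and $R_L:=\delta_0B^{-1/2}L^{-1/4}$. If $w(x_0)\leq L$ and $0<R\leq R_L$, then, with $G_R(y)=(|y-x_0|^{-1}-R^{-1})_+$,
$$\fint_{\partial B(x_0,R)}w+\int G_R\,g\ =\ w(x_0)+\int G_R\,f\ \leq\ 2L\,.$$
\end{lemma}

\begin{proof}
The equality is Green's formula. We call $Y(R)$ the common value and take $x_0=0$. For $y,z$ in the closed unit ball put $a=|y-z|$, $b=1-|z|$ and $k(y,z)=2a^{-1}(a+2b)^{-1}$. Since $1-|y|\leq a+b$, the Green function of this ball satisfies
$$G(y,z)=\frac1a-\frac1{\sqrt{a^2+(1-|y|^2)(1-|z|^2)}}\leq\frac1a-\frac1{a+2b}\leq k(y,z)\,G(0,z)\,.$$
For $|z|=1$, the Poisson kernel $(1-|y|^2)a^{-3}$ is also at most $k(y,z)$. We write the Green representation of $w$ in $B(0,R)$ and drop the negative contribution of $f$. This gives $w(Ry)\leq\int k(y,z)\,dm(z)$, where $m$ is a positive measure of mass $Y(R)$. Now
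$$k(y,z)^{3/2}G(0,y)\leq C\,a^{-3/2}(a+2b)^{-1/2}|y|^{-1}.$$
The right-hand side is at most $Ca^{-3/2}|y|^{-1}$ if $|z|\leq\frac12$, and at most $Ca^{-2}|y|^{-1}$ if $|z|\geq\frac12$. So its integral over $|y|<1$ is bounded uniformly in $z$. By Jensen's inequality,
$$Y(R)\leq L+CBR^2\,Y(R)^{3/2}.$$
If $\delta_0$ is small, this forbids the value $Y(R)=2L$ for $R\leq R_L$. Since $Y$ is continuous and $Y(0^+)\leq L$, the lemma follows.
\end{proof}

The second one is a standard iteration.

\begin{lemma}\label{iteration}
Let $\beta>1$ and $A\geq1$. Let $n\geq0$ be a bounded function on $[1,2]$ such that $n(s)^\beta\leq A(s'-s)^{-2}n(s')$ whenever $s<s'$. Then $n(1)\leq C(A,\beta)$.
\end{lemma}

\begin{proof}
With $s_j=2-2^{-j}$ we have $n(s_{j-1})\leq(4^jA\,n(s_j))^{1/\beta}$. Since $n$ is bounded, we get $n(1)\leq\prod_{j\geq1}(4^jA)^{\beta^{-j}}$.
\end{proof}

\subsection{Local estimates for Dirac-Fock.}

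The condition $\kappa<1$ enters through the next lemma. A related bound, without exchange, is proved in \cite{FLT}.

\begin{lemma}\label{coercive}
Let $\kappa<1$, $Z\leq\kappa c$ and $\gamma\in\Gamma_{\leq\kappa c}$. Then for all $\psi\in H^{1/2}$,
$$\big\||D|^{1/2}\psi\big\|\leq C_\kappa\big\||D|^{-1/2}D_\gamma\psi\big\|\,.$$
\end{lemma}

\begin{proof}
For all $a,b\in\R^3$ one has $\big\||x-a|^{-1/2}D^{-1}|x-b|^{-1/2}\big\|\leq1/c$. This is classical for $a=b$ \cite{Kato}, and it is \cite[Theorem 1.3]{AQ} for $a\neq b$. Given $f\in\mathcal H$, put $f_a=V^{-1/2}|x-a|^{-1/2}f$. Then $V^{1/2}f=\int|x-a|^{-1/2}f_a\,d\nuc(a)$ and $\int\|f_a\|^2d\nuc(a)=\|f\|^2$. The Cauchy-Schwarz inequality thus gives
\begin{equation}\label{BS}
\|V^{1/2}D^{-1}V^{1/2}\|\leq\kappa\,.
\end{equation}
The same bound holds for $U_\gamma$, hence for $W=W_\gamma$, because $W^{1/2}=QU_\gamma^{1/2}$ with $\|Q\|\leq1$. (The inequality of \cite{EPS,Tix} gives these bounds with $(\frac\pi4+\frac1\pi)\kappa$ in place of $\kappa$. This suffices when that number is less than one.)

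Put $f=D_\gamma\psi$, $f_1=V^{1/2}\psi$ and $f_2=W^{1/2}\psi$, so that
$$\psi=D^{-1}\big(f+V^{1/2}f_1-W^{1/2}f_2\big)\,.$$
We pair this identity with $V^{1/2}f_1+W^{1/2}f_2$ and take the real part. The terms containing both $f_1$ and $f_2$ cancel. Since $V,W\leq\frac\pi2|D|$, we find
$$(1-\kappa)(\|f_1\|^2+\|f_2\|^2)\leq C(\|f_1\|+\|f_2\|)\,\big\||D|^{-1/2}f\big\|\,.$$
Inserting this bound in the formula for $\psi$ proves the lemma.
\end{proof}

{\bf Until the end of Section \ref{sec:radius}, $\gamma$ is an Aufbau solution and we drop the index $\gamma$ from $\rho$, $U$, $K$.} We may write $\gamma=\sum_in_i|\psi_i\rangle\langle\psi_i|$, where $(\psi_i)$ is orthonormal, $0<n_i\leq1$ and
$$D\psi_i=(\lambda_i+\phi+K)\psi_i\,,\qquad0<\lambda_i\leq\mu\,.$$
We set
$$\eps=c^2-\mu\geq0\,,\qquad\Phi=\phi-\eps\,.$$
We say that $\gamma$ is {\it $M$-tame} if $c\geq20$ and
\begin{equation}\label{tame}
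\phi\geq-\frac{c^2}2\ \hbox{ on }\R^3,\qquad\phi\leq\frac{c^2}2\ \hbox{ on }\{d\geq\tfrac14\},\qquad\sup_x\rho\big(B(x,1/c)\big)\leq M\,.
\end{equation}

\begin{prop}\label{apriori}
For every $\kappa<1$ there are $c_\kappa,\nu,M>0$ such that $\gamma$ is $M$-tame whenever $c\geq c_\kappa$, $Z\leq\kappa c$ and $N\leq\nu c^{3/2}$.
\end{prop}

\begin{proof}
In this proof the constants depend on $\kappa$. Let $E=c^2+\|U\|_\infty$ and $r=c/E$. Let $0\leq\chi\leq1$ be Lipschitz and vanish outside $B(x,s'r)$, with $s'\leq2$. Put $t^2=\tr(|p|\chi\gamma\chi)<\infty$. We have
$$(D-V)(\chi\psi_i)=\big(\chi(\lambda_i-U)-ic\,\alp\cdot\nabla\chi\big)\psi_i+\chi K\psi_i\,.$$
By Kato's inequality, $\||p|^{-1/2}f\|\leq(\pi r)^{1/2}\|f\|$ if $f$ vanishes outside $B(x,2r)$. The same inequality, applied in the first variable of the kernel, gives $\||p|^{-1/2}\chi K\|_{\sigma_2}\leq\frac\pi2\||p|^{1/2}\chi\gamma\|_{\sigma_2}\leq\frac\pi2t$. So Lemma \ref{coercive} for the operator $D-V$, together with $|D|\geq c|p|$, yields
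$$c\,t\leq Cr^{1/2}\big(E+c\|\nabla\chi\|_\infty\big)\rho(B(x,s'r))^{1/2}+Ct\,.$$
For $c$ large we deduce
$$r\,t^2\leq C\big(1+r\|\nabla\chi\|_\infty\big)^2\rho(B(x,s'r))\,.$$
By \eqref{LT}, Lemma \ref{iteration} applies to $n(s)=\rho(B(x,sr))$ with $\beta=4/3$. Hence $\rho(B(x,r))\leq C$ for all $x$.

Taking now $\chi=1$ on $B(x,r)$ and $s'=2$, we get $t^2\leq C/r$. So $\int_{B(x,r)}\rho(y)|x-y|^{-1}dy\leq C/r$ by Kato's inequality, and
$$U(x)\leq\frac Cr+\int_r^\infty\min\Big(N,\frac{Cs^3}{r^3}\Big)\frac{ds}{s^2}\leq\frac{C(1+N^{2/3})}c\,E\leq\frac E3$$
if $c_\kappa$ is large and $\nu$ is small. Thus $U\leq c^2/2$ and $r\geq2/(3c)$. This proves the first and third conditions in \eqref{tame}. The second holds because $\phi\leq Z/d$.
\end{proof}

{\bf From now on $\gamma$ is assumed to be $M$-tame.} We describe the exchange term by the hole density $\rho_x(y)=|\gamma(x,y)|^2/\rho(x)$. Here $|\cdot|$ is the Hilbert-Schmidt norm of matrices, and $\rho_x=0$ if $\rho(x)=0$. One has $0\leq\rho_x\leq\rho$ and $\int\rho_x\leq1$. We define
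$$v(x)=\int\frac{\rho_x(y)}{|x-y|}\,dy\ \leq\ \omega(x)=\Big(\int\frac{\rho_x(y)}{|x-y|^2}\,dy\Big)^{1/2}.$$
We also introduce the increasing, $2$-Lipschitz function $j(y)=2y_+-\frac15y_-$, and we write $t_\chi^2=\sum_in_i\|\nabla(\chi\psi_i)\|^2$. Here is the localization formula.

\begin{lemma}\label{KG}
Let $\chi$ be real, bounded and Lipschitz. Assume that, for some $s>0$, the $s$-neighborhood of its support carries a nuclear charge at most $c/4$. Then $t_\chi<\infty$ and
\begin{equation}\label{exch}
\|\chi K\|_{\sigma_2}^2=\int\chi^2\omega^2\rho\leq4t_\chi^2\,,
\end{equation}
\begin{equation}\label{KGineq}
t_\chi^2\leq\int|\nabla\chi|^2\rho+\int\chi^2P\rho\,,\qquad P:=j(\Phi+v)+\frac{2\Phi_+^2+17\omega^2}{c^2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $V_1$ be the potential of the nuclear charge in that neighborhood. The functions $(D-V_1)(\chi\psi_i)$ are bounded in $L^2$, uniformly in $i$. By the inequalities of Hardy and Kato, $D-V_1$ is an isomorphism from $H^1$ to $L^2$ and is injective on $H^{1/2}$. So the $\chi\psi_i$ are bounded in $H^1$, and $t_\chi<\infty$. Hardy's inequality in the variable $x$, applied to $\chi(x)\gamma(x,y)$, gives \eqref{exch}.

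We now compute the norm of $D(\chi\psi_i)=\chi D\psi_i-ic\,\alp\cdot\nabla\chi\,\psi_i$. The functions $(\lambda_i+\phi)\psi_i^*\alpha_k\psi_i$ and
$$\sum_in_i(K\psi_i)(x)^*\alpha_k\psi_i(x)=\int\frac{\tr_{\C^4}\big(\gamma(x,y)^*\alpha_k\gamma(x,y)\big)}{|x-y|}\,dy$$
are real. So the cross terms vanish after summation over $i$. With $b_i=\lambda_i+\phi-c^2$, the identity $D^2=-c^2\Delta+c^4$ gives
$$t_\chi^2=\int|\nabla\chi|^2\rho+\int\chi^2\sum_in_i\Big(2(b_i+v)|\psi_i|^2+c^{-2}|b_i\psi_i+K\psi_i|^2\Big)\,.$$
We use $|b_i\psi_i+K\psi_i|^2\leq\frac{27}{25}b_i^2|\psi_i|^2+\frac{27}2|K\psi_i|^2$, and Bessel's inequality $\sum_i|K\psi_i|^2\leq\omega^2\rho$.

Write $b=b_i$ and $y=b+v$. By \eqref{tame}, $-\frac32c^2\leq b\leq\Phi$. Since $b_-\leq y_-+v$, we have
$$b_-^2\leq\tfrac32c^2y_-+\tfrac1{10}b_-^2+\tfrac52v^2,\qquad\hbox{that is,}\qquad\tfrac{27}{25}b_-^2\leq\tfrac95c^2y_-+3v^2.$$
As $2y+\frac95y_-=j(y)\leq j(\Phi+v)$, $b_+\leq\Phi_+$ and $v\leq\omega$, we obtain \eqref{KGineq}.
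\end{proof}

We fix a smooth radial probability density $\eta$ supported in the unit ball. We put $\eta_r=r^{-3}\eta(\cdot/r)$ and $\tilde f=f*\eta_{1/c}$. By Newton's theorem,
\begin{equation}\label{newton}
\tilde\phi(x)-\phi(x)\leq\int_{B(x,1/c)}\frac{\rho(y)}{|x-y|}\,dy\,,\qquad\hbox{and}\quad\tilde\phi(x)\geq\phi(x)\ \hbox{ if }d(x)\geq1/c\,.
\end{equation}

\begin{lemma}\label{local}
Let $0<r\leq1$ and $r'>2r$. Let $z$ and $V_1$ be the mass and the potential of the restriction of $\nuc$ to $B(x,r')$. Assume that $z\leq c/20$ and that $\Phi\leq a+V_1$ on $B(x,2r)$, for a real number $a\leq c^2$.\smallskip

$\bullet$ For every Lipschitz function $\chi$ vanishing outside $B(x,2r)$,
\begin{equation}\label{cacc}
\frac12t_\chi^2+\frac{a_-}5\int\chi^2\rho\leq\int|\nabla\chi|^2\rho+\big(6a_++16(1+z)^2\big)\int\chi^2\rho\,.
\end{equation}

$\bullet$ If moreover $r\geq4/c$ and $a_++z^2\leq Ar^{-2}$, then, with $C_A$ depending only on $A$,
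\begin{equation}\label{pauli}
\rho(B(x,r))\leq C_A\,,\qquad\int_{B(x,r/2)}\frac{\rho(y)}{|x-y|}\,dy\leq\frac{C_A}r\,,\qquad\tilde\rho(x)\leq\frac{C_A}{r^3}\,.
\end{equation}
\end{lemma}

\begin{proof}
On $B(x,2r)$ we have
\begin{equation}\label{Pbound}
P\leq6a_+-\tfrac15a_-+2(V_1+\omega)+c^{-2}(4V_1^2+17\omega^2)\,.
\end{equation}
Hardy's inequality gives $\int\chi^2V_1^2\rho\leq4z^2t_\chi^2$. With \eqref{exch}, the last term of \eqref{Pbound} therefore contributes at most $c^{-2}(16z^2+68)t_\chi^2\leq\frac14t_\chi^2$ to \eqref{KGineq}. The preceding term contributes at most
$$4(1+z)\,t_\chi\Big(\int\chi^2\rho\Big)^{1/2}\leq\tfrac14t_\chi^2+16(1+z)^2\int\chi^2\rho\,.$$
This proves \eqref{cacc}.

The first bound in \eqref{pauli} follows from \eqref{cacc}, \eqref{LT} and Lemma \ref{iteration} with $\beta=5/3$. Next, take $\chi=1$ on $B'=B(x,r/2)$ and $\chi=0$ outside $B(x,r)$. Then $t_\chi^2\leq C_Ar^{-2}$, so, with $Q=r^{-2}+V_1+\omega$,
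\begin{equation}\label{twobounds}
\int_{B'}\frac{\rho(y)}{|x-y|^2}\,dy\leq C_Ar^{-2},\qquad\int_{B'}Q^2\rho\leq C_Ar^{-4}.
\end{equation}
The second bound in \eqref{pauli} follows by the Cauchy-Schwarz inequality.

For the third, let $g=\eta_{1/c}*|\cdot-x|^{-1}$, so that $0<g(y)\leq\min(|x-y|^{-1},Cc)$. We take $\chi=\zeta\sqrt g$, where $\zeta\in C_c^\infty(B')$ is a standard cut-off equal to $1$ on $B(x,r/4)$. Then $-\Delta(\chi^2)=4\pi\eta_{1/c}(\cdot-x)+O(r^{-3})\1_{B'}$. Expanding $t_\chi^2$ and integrating by parts, we find
$$t_\chi^2-\int|\nabla\chi|^2\rho\geq-\frac12\int\rho\,\Delta(\chi^2)\geq2\pi\tilde\rho(x)-C_Ar^{-3}.$$
By \eqref{KGineq}, \eqref{Pbound} and \eqref{twobounds}, the left-hand side is at most
$$C_A\int_{B'}\Big(\frac Q{|x-y|}+\frac{Q^2}c\Big)\rho\,dy\leq C_A\big(r^{-3}+c^{-1}r^{-4}\big)\leq C_Ar^{-3}.\qedhere$$
\end{proof}

\subsection{The maximum principle.}

In this subsection and in Section \ref{sec:excess}, constants may depend on $M$, but on nothing else. We can now prove \eqref{TFintro}.

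\begin{thm}\label{TF}
Let $\gamma$ be $M$-tame. There are $B\geq1$, depending only on $M$, and $0\leq T\leq C$ such that
\begin{equation}\label{TFineq}
w:=\tilde\phi+T\geq0\qquad\hbox{and}\qquad\tilde\rho\leq B\,w^{3/2}\qquad\hbox{on }\R^3.
\end{equation}
Moreover $\eps\leq C(1+(Z-N)_+)^2$.
\end{thm}

\begin{proof}
By \eqref{tame}, $\tilde\rho\leq\|\eta\|_\infty Mc^3$. We choose $B\geq1$ larger than the constant $C_{454}$ of \eqref{pauli}, and so large that $(\tilde\rho/B)^{2/3}\leq(c/400)^2$. We define
$$T:=\sup_{\R^3}\big((\tilde\rho/B)^{2/3}-\tilde\phi\big)\,.$$
Both $\tilde\rho$ and $\tilde\phi$ are smooth and vanish at infinity. So $0\leq T<\infty$ and \eqref{TFineq} holds. If $T>0$, the supremum is attained at some point $x_*$. We have to bound $T$ and $\eps$.\medskip

{\it Step 1: consequences of Lemma \ref{harnack}.} This lemma applies to $w$, with $f=\tilde\rho$ and $g=\tilde\nuc$. Suppose that $w(x_0)\leq L$ and $1/c\leq r\leq R_L/10$. Let $z$ and $V_1$ be the mass and the potential of $\nuc$ restricted to $B(x_0,4r)$. We claim that
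\begin{equation}\label{low}
z\leq20rL\,,\qquad\rho(B(x_0,4r))\leq20rL\,,\qquad\Phi\leq54L-T-\eps+V_1\ \hbox{ on }B(x_0,2r)\,.
\end{equation}
The first two bounds hold because $G_{10r}\geq1/(10r)$ on $B(x_0,5r)$. For the third, note that $\phi-V_1$ is subharmonic in $B(x_0,4r)$ and is at most $\phi$. So its value at $y\in B(x_0,2r)$ is at most
$$\fint_{B(y,r)}\tilde\phi\leq27\fint_{B(x_0,3r)}w-T\leq54L-T\,.$$

{\it Step 2: if $T>0$ then $w(x_*)\leq L_0:=(10/\delta_0)^4B^2$.} Let $L=w(x_*)=(\tilde\rho(x_*)/B)^{2/3}$ and suppose that $L>L_0$. Then $r=L^{-1/2}$ satisfies $400/c\leq r\leq R_L/10\leq1$. By \eqref{low}, Lemma \ref{local} applies at $x_*$ with $a=54r^{-2}$, $z\leq20/r\leq c/20$ and $A=454$. It gives
$$BL^{3/2}=\tilde\rho(x_*)\leq C_{454}L^{3/2},$$
which contradicts the choice of $B$.\medskip

{\it Step 3: a superharmonic function.} Let $L\geq2L_0+3$ and $r=R_L/10$. In this step and the next we assume that
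\begin{equation}\label{deep}
T+\eps\geq C_*L^{3/2},
\end{equation}
where $C_*$ is a large constant to be chosen independently of $L$. By Step 2 and \eqref{tame}, $T+\eps\leq L_0+\frac32c^2$. So for $C_*$ large, \eqref{deep} implies $r\geq4/c$ and $20rL\leq c/20$.

Consider the radial probability densities $\zeta_1=\eta_{1/c}*\eta_{r/4}$ and $\zeta_2=\1_{B(0,r)}/|B(0,r)|$. The first is supported in $B(0,r/2)$ and is bounded by $Cr^{-3}$. The kernel $(\zeta_1-\zeta_2)*|x|^{-1}$ vanishes outside $B(0,r)$ and is bounded by $C/r$. Let $g$ be its convolution with $\rho$. Then $g$ is continuous and integrable, it vanishes at infinity, and
$$-\Delta g=4\pi(\rho*\zeta_1-\rho*\zeta_2)\,.$$

We call a point $x$ {\it low} if $(w*\eta_{r/4})(x)\leq L$. In that case there is $x_0\in B(x,r/4)$ with $w(x_0)\leq L$, and \eqref{low} holds. In particular $|g(x)|\leq\frac12C_1L$, for a constant $C_1\geq1$ independent of $C_*$. We apply \eqref{cacc} around $x_0$ with $a=54L-T-\eps$, taking $\chi=1$ on $B(x,r/2)$ and $\chi=0$ outside $B(x,r)$. Since $(1+z)^2\leq CL^{3/2}$ and $r^{-2}\leq CL^{1/2}$, we find
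$$(C_*-C)\,L^{3/2}\rho(B(x,r/2))\leq CL^{1/2}\rho(B(x,r))\,.$$
We now fix $C_*$ so large that this implies
\begin{equation}\label{agmon}
2C_1L\,(\rho*\zeta_1)(x)\leq(\rho*\zeta_2)(x)\quad\hbox{at every low point }x\,.
\end{equation}
Let $\tau(s)=\max(-1,\min(s,1))$ and
$$f:=\phi*\zeta_1-\tau\Big(\frac g{C_1L}\Big)\,,\qquad\ell:=L-1-T\,.$$
Note that $\phi*\zeta_1=w*\eta_{r/4}-T$. So every point of the open set $\{f<\ell\}$ is low. On this set the truncation $\tau$ is inactive, and by \eqref{agmon},
$$\frac{\Delta f}{4\pi}=-\nuc*\zeta_1+\Big(1+\frac1{C_1L}\Big)\rho*\zeta_1-\frac{\rho*\zeta_2}{C_1L}\leq0\,.$$
Hence $F:=\min(f,\ell)$ is superharmonic on all of $\R^3$. Since $f$ vanishes at infinity, the minimum principle gives $F\geq\min(0,\ell)$.

If $T>0$, Step 2 and Lemma \ref{harnack} give $f(x_*)\leq2L_0+1-T<\ell$. This is compatible with $F\geq\min(0,\ell)$ only if $f(x_*)\geq0$. We conclude that \eqref{deep} implies
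\begin{equation}\label{Tbound}
T\leq2L_0+1\,.
\end{equation}
In particular $\ell\geq1$, $F\geq0$, and $F=f$ near infinity.\medskip

{\it Step 4: the total charge.} Since $N>0$, inequality \eqref{agmon} cannot hold everywhere, as one sees by integration. So some point $x_1$ is not low. If $x_0\in B(x_1,r/2)$ and $w(x_0)\leq L'\leq L$ with $L'>0$, Lemma \ref{harnack} gives
$$L<(w*\eta_{r/4})(x_1)\leq C\fint_{B(x_0,r)}w\leq2CL'.$$
Therefore $w\geq L/C_2$ on $B(x_1,r/2)$, for a constant $C_2\geq1$. It follows that $F\geq L/C_2-T-1$ on $B(x_1,r/4)$. By the minimum principle,
$$F(x)\geq\Big(\frac L{C_2}-T-1\Big)\frac r{4|x-x_1|}\qquad\hbox{for }|x-x_1|\geq r/4\,.$$
As $s\to\infty$, $s\fint_{\partial B(x_1,s)}\phi*\zeta_1$ tends to $Z-N$ by Newton's theorem. Since $g\in L^1$, $s\fint_{\partial B(x_1,s)}|g|$ tends to zero along a sequence. Thus \eqref{deep} also implies
\begin{equation}\label{Qbound}
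Z-N\geq\Big(\frac L{C_2}-2L_0-2\Big)\frac{R_L}{40}\,.
\end{equation}

{\it Step 5: conclusion.} Take first $L=2L_0+3$. Either \eqref{deep} fails or \eqref{Tbound} holds, and in both cases $T\leq C$. Take next $L=C_3(1+(Z-N)_+)^{4/3}$. For $C_3$ large, \eqref{Qbound} is false, because $LR_L=\delta_0B^{-1/2}L^{3/4}$. So \eqref{deep} fails, and $\eps\leq C_*L^{3/2}$.
\end{proof}

\section{The bound on the excess charge.}\label{sec:excess}

Up to now we have not used the fact that all the levels in $(0,\mu)$ are occupied. This property gives an upper bound of Sommerfeld type, as in \cite{Sol03}. We prove it with a Keller-Osserman barrier and a single trial spinor.

\begin{lemma}\label{sommerfeld}
Let $\gamma$ be $M$-tame and $0<R\leq1$. If the closure of $B(x_1,R)$ does not meet $S$ and $\phi\leq c^2/2$ on it, then $\Phi(x_1)\leq CR^{-4}$.
\end{lemma}

\begin{proof}
We may assume that $\Phi(x_1)>0$. Let $b(x)=(R^2-|x-x_1|^2)^{-4}$, and let $x_0$ be a maximum point of $\Phi/b$ in the ball. Put $L=\Phi(x_0)>0$ and $s=R-|x_0-x_1|$. Then $\Phi(x_1)\leq16Ls^4R^{-4}$. So it is enough to show that $\vartheta:=(Ls^4)^{-1/2}$ cannot be too small.

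Let $r=\Lambda L^{-1/2}$, with $\Lambda\geq1$ to be fixed. We have $r/s\leq\Lambda\vartheta$ and $L^{-1/2}\leq\vartheta$. So for $\vartheta$ small, $8r\leq s$ and $L\geq1$. Taylor's formula for $b$ and the inequality $\Phi\leq Lb/b(x_0)$ give
$$\Phi-L\leq CLr/s\ \hbox{ on }B(x_0,4r)\,,\qquad\fint_{\partial B(x_0,4r)}(\Phi-L)\leq CLr^2/s^2.$$
In this ball $\Delta\Phi=4\pi\rho$. The second inequality and Green's formula imply
\begin{equation}\label{few}
\rho(B(x_0,2r))\leq CLr^3/s^2=C\Lambda^3\vartheta\,.
\end{equation}
By the first inequality, $CLr/s+L-\Phi$ is a nonnegative superharmonic function. The weak Harnack inequality \cite[Theorem 8.18]{GT} bounds its quadratic mean on $B(x_0,r)$ by a multiple of its value at $x_0$. Hence
\begin{equation}\label{flat}
\Big(\fint_{B(x_0,r)}|\Phi-L|^2\Big)^{1/2}\leq C\Lambda\vartheta L\,.
\end{equation}
We use \eqref{cacc} with $z=0$, $a=\min(CL,c^2/2)$ and a cut-off $\chi$ equal to $1$ on $B(x_0,r)$. With \eqref{exch} and \eqref{few}, it gives $\|K\chi\|^2\leq CL\Lambda^3\vartheta$.

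For any $f\in C_c^\infty(\R^3,\C^2)$ one has the identity
\begin{equation}\label{spinor}
(D-c^2)\hat f=\begin{pmatrix}-\frac12\Delta f\\0\end{pmatrix},\qquad\hbox{where}\quad\hat f:=\begin{pmatrix}f\\-\frac i{2c}\boldsymbol\sigma\cdot\nabla f\end{pmatrix}.
\end{equation}
We take $f=r^{-3/2}f_0((\cdot-x_0)/r)$, where $f_0$ is a fixed normalized function supported in the unit ball. Since $L\leq c^2/2$ we have $cr\geq1$, so $|\hat f|\leq Cr^{-3/2}$. Moreover $\|\hat f\|\geq1$. From $D_\gamma-\mu+L=(D-c^2)-(\Phi-L)-K$ and the preceding estimates,
$$\|(D_\gamma-\mu+L)\hat f\|\leq CL\big(\Lambda^{-2}+\Lambda\vartheta+(\Lambda^3\vartheta)^{1/2}\big)\leq L/2\,,$$
provided we first fix $\Lambda$ large and then take $\vartheta$ small. Now $\mu-L=c^2-\phi(x_0)\geq L$, so the interval of center $\mu-L$ and radius $L$ lies in $(0,\mu)$. By \eqref{scf} and the spectral theorem,
$$\rho(B(x_0,r))\,\|\hat f\|^2\geq\langle\hat f,\gamma\hat f\rangle\geq\|\hat f\|^2-\tfrac14\geq\tfrac34\|\hat f\|^2.$$
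For $\vartheta$ small this contradicts \eqref{few}.
\end{proof}

With $R=1/4$, the lemma gives $\Phi\leq C$ on $\{d\geq1/2\}$. We can then apply \eqref{pauli} with $r=1/4$ and $z=0$. Together with \eqref{newton} and Theorem \ref{TF}, this shows that
\begin{equation}\label{outer}
\Phi(x)\leq C\,,\qquad\phi(x)\geq-C\,,\qquad\rho(B(x,\tfrac14))\leq C\qquad\hbox{whenever }d(x)\geq1\,.
\end{equation}

We now recall some facts from potential theory (see \cite{AG}). Let $O$ be the unbounded component of $\{d>1\}$. Each point of $\partial O$ belongs to a closed unit ball disjoint from $O$, so it is regular for the Dirichlet problem. The equilibrium measure $\mathfrak e$ of $\{d\leq1\}$ has mass $\cC$ and is supported in $\partial O\subset\{d=1\}$. We put
$$u=\mathfrak e*|x|^{-1},\qquad h=1-u\,.$$
The function $u$ is continuous, equals $1$ outside $O$, and is harmonic in $O$. Comparison with the potential of a unit ball centered on $S$ gives $1/d\leq u<1$ in $O$.

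Let $G$ be the Green function of $O$, extended by zero. It is symmetric and nonnegative. The maximum principle gives
\begin{equation}\label{green}
0\leq\frac1{|x-y|}-G(x,y)\leq\frac1{d(x)-1}\qquad\hbox{for }x\in O,\ y\in\R^3.
\end{equation}
As $|x|\to\infty$, $|x|u(x)\to\cC$, and $|x|G(x,y)\to h(y)$ locally uniformly in $y$.

To remove the self-interaction of the electrons we truncate $G$. For $x,y\in O$ we set
$$k(x,y)=\min\Big(G(x,y),\frac4{d(y)}\Big)\,,\qquad J(x)=\int_Ok(x,y)\rho(y)\,dy\,.$$
Note that $k(x,y)\leq5/d(x)$, since either $d(y)\geq\frac45d(x)$ or $|x-y|\geq\frac15d(x)$. The next lemma takes the place of the triangle inequality in Lieb's argument.

\begin{lemma}\label{weak}
For every $t>0$, $\displaystyle\int_{O\cap\{d\geq3,\ J\leq tu\}}h\rho\leq C\,t\,\cC$.
\end{lemma}

\begin{proof}
Let $A$ be a compact subset of the domain of integration, and let $J_A(x)=\int_Ak(x,y)\rho(y)dy$. Let $A'\subset O$ be the union of the closed balls of center $x'\in A$ and radius $d(x')/4$. For $x\notin A'$ and $y\in A$ we have $k(x,y)=G(x,y)$. So the continuous function $J_A$ is harmonic in $O\setminus A'$. It vanishes on $\partial O$ and at infinity.

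Let $x',y\in A$, $d'=d(x')$ and $|x-x'|\leq d'/4$. We claim that $k(x,y)\leq Ck(x',y)$. If $|x'-y|\geq d'/3$, this follows from Harnack's inequality for $G(\cdot,y)$ in $B(x',d'/3)$. Otherwise $3/d'\leq4/d(y)\leq6/d'$, and \eqref{green} gives $G(x',y)\geq3/(2d')$. The claim holds in this case too.

Harnack's inequality also gives $u(x')\leq Cu(x)$. Hence $J_A(x)\leq CJ(x')\leq Ctu(x)$ on $A'$. By the maximum principle, $J_A\leq Ctu$ on $O$. Multiplying by $|x|$ and letting $|x|\to\infty$, we get $\int_Ah\rho\leq Ct\,\cC$.
\end{proof}

\begin{prop}\label{exterior}
If $\gamma$ is $M$-tame, then $m:=\int h\rho\leq C\,\cC$.
\end{prop}

\begin{proof}
We begin with the layer $\{d\leq3\}$. The function $h$ is nonnegative and subharmonic, and $\Delta h=4\pi\mathfrak e$. If $y\in S$, then $h$ vanishes on $B(y,1)$, so Green's formula gives $\fint_{\partial B(y,s)}h\leq\mathfrak e(B(y,s))$. By subharmonicity, $\sup_{B(y,4)}h\leq C\mathfrak e(B(y,5))$. Moreover $\rho(B(y,4)\cap O)\leq C$ by \eqref{outer}. Summing over a maximal $1$-separated subset of $S$, we get
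\begin{equation}\label{layer}
\int_{\{d\leq3\}}h\rho\leq C\,\cC\,.
\end{equation}

We turn to the exterior region. The function $\Phi+\int G(\cdot,y)\rho(y)dy$ is harmonic in $O$. It is at most $C$ on $\partial O$ and tends to $-\eps$ at infinity. So it is at most $Cu$. For $x\in O$ with $d(x)\geq2$, we use \eqref{green}, $0\leq\rho_x\leq\rho$ and $\int\rho_x\leq1$ to obtain
\begin{align*}
Y(x):=\Phi(x)+v(x)&\leq Cu(x)+\frac2{d(x)}-\int_OG(x,y)(\rho-\rho_x)(y)\,dy\\
&\leq Cu(x)+\frac2{d(x)}-\int_Ok(x,y)(\rho-\rho_x)(y)\,dy\ \leq\ C'u(x)-J(x)\,.
\end{align*}

For $s>0$, we apply Lemma \ref{KG} to
$$\chi=\min\big(1,(d-2)_+\big)\Big(\frac h{u+s}\Big)^{1/2}.$$
At a point $x\in O$ with $d(x)\geq2$, both $u$ and $h$ are positive and harmonic in $B(x,d(x)/2)$. So $|\nabla u|\leq Cu/d$ and $|\nabla h|\leq Ch/d$. Thus $\chi$ is bounded and Lipschitz, and $|\nabla\chi|^2\leq Ch/(ud^2)\leq Ch$.

On the support of $\chi$ we have $2c^{-2}\Phi_+^2\leq\Phi_+\leq Y_+$, and
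$$j(Y)+Y_+=\tfrac15Y+\tfrac{14}5Y_+\leq3C'u-\tfrac15J\,.$$
The term containing $\omega$ in \eqref{KGineq} is absorbed by $t_\chi^2$, thanks to \eqref{exch}. Therefore $\int\chi^2J\rho\leq Cm$. Letting $s\to0$, we find
$$\int_{O\cap\{d\geq3\}}\frac Ju\,h\rho\leq C''m\,.$$
So the part of $O\cap\{d\geq3\}$ where $J>2C''u$ contributes at most $m/2$ to $m$. By Lemma \ref{weak} and \eqref{layer}, $m\leq m/2+C\,\cC$. Since $m\leq N<\infty$, the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c_\kappa,\nu,M$ from Proposition \ref{apriori}, and increase $c_\kappa$ so that $\nu c_\kappa^{1/2}\geq1$. If $c<c_\kappa$, then $N$ and $c^2-\mu$ are bounded in terms of $\kappa$. Since $\cC\geq1$, there is nothing to prove.

If $c\geq c_\kappa$, then $\gamma$ is $M$-tame, and \eqref{fermi} is contained in Theorem \ref{TF}. As $u=1$ on $S$, we have
$$\int\phi\,d\mathfrak e=\int u\,d\nuc-\int u\rho=Z-N+m\,.$$
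The left-hand side is at least $-C\,\cC$ by \eqref{outer}. So \eqref{excess} follows from Proposition \ref{exterior}.
\end{proof}

\section{The size of heavy atoms.}\label{sec:radius}

In this section we prove Theorem \ref{radius}. We omit the index $n$, and constants depend on $\kappa$. Since $c\geq Z$, we have $cr^3\to\infty$. So for $n$ large $\gamma$ is $M$-tame. Since $\cC\leq2$, Theorem \ref{main} gives $\eps\leq C$ and $0\leq N-Z\leq C$. It is enough to prove the convergence after extraction of a subsequence.\medskip

{\it Step 1: compactness.} Let $x$ stay in a compact subset of $\R^3\setminus\{0\}$, and let $n$ be large. On $B(rx,r|x|/2)$ we have $\phi\leq4Z/(r|x|)\leq c^2/2$. Lemma \ref{sommerfeld} then gives $r^4\phi(rx)\leq C|x|^{-4}+o(1)$.

For a lower bound, let $R=4r|x|$ and define $L$ by $R_L=R$. The support of $\tilde\nuc$ lies in $B(rx,R/2)$. If we had $w(rx)\leq L$, Lemma \ref{harnack} would give $Z/R\leq2L\leq CR^{-4}$. This is impossible because $Zr^3\to\infty$. So $r^4\tilde\phi(rx)\geq C^{-1}|x|^{-4}-o(1)$. In these two bounds, $C$ does not depend on the compact set.

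Next we apply \eqref{pauli} at the point $rx$, with radius $r^2$, $z=0$ and $a=O(r^{-4})$. Together with \eqref{newton}, it gives
\begin{equation}\label{densitybound}
\tilde\rho(rx)=O(r^{-6})\,,\qquad\tilde\phi(rx)-\phi(rx)=O(r^{-2})\,.
\end{equation}
Thus $r^4\tilde\phi(r\,\cdot)$ and its Laplacian are locally bounded in $\R^3\setminus\{0\}$. After extraction, this function converges in $C^1_{\rm loc}$ to a limit $\phi_\infty$ such that
\begin{equation}\label{twosided}
C^{-1}\leq|x|^4\phi_\infty(x)\leq C\,.
\end{equation}
The functions $r^4\phi(r\,\cdot)$ converge locally uniformly to the same limit.\medskip

{\it Step 2: the limiting equation.} We use coherent states. Fix $x\neq0$ and a real, radial, normalized $f_0\in C_c^\infty(B(0,1))$. Put $l=r^{3/2}$ and $f=l^{-3/2}f_0((\cdot-rx)/l)$. Let $e_1,\dots,e_4$ be the canonical basis of $\C^4$. For $\xi\in\R^3$ we define
$$g_{\xi,k}(y)=f(y)\,e^{i\xi\cdot y/r^2}e_k\,,\qquad m_k(\xi)=\langle g_{\xi,k},\gamma g_{\xi,k}\rangle\in[0,1]\,.$$
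By \eqref{densitybound}, $\rho(B(rx,2l))=O(l^3r^{-6})$. So \eqref{cacc} gives $t_f^2=O(r^{-10})$. Plancherel's formula then yields
\begin{equation}\label{planch}
r^6\int f^2\rho=\sum_k\int\frac{m_k(\xi)\,d\xi}{(2\pi)^3}\,,\qquad\sum_k\int\frac{|\xi|^2m_k(\xi)\,d\xi}{(2\pi)^3}=r^{10}t_f^2=O(1)\,.
\end{equation}
In the same way, \eqref{cacc} and \eqref{exch} give $\|K\1_{B(rx,l)}\|=O(l^{3/2}r^{-5})=o(r^{-4})$.

Let $\xi$ be fixed. For $k=3,4$ we have $\|(D_\gamma+c^2)g_{\xi,k}\|=O(cr^{-2}+r^{-4})=o(c^2)$. Since $\gamma\leq\1_{\R_+}(D_\gamma)$, it follows that $m_k(\xi)\to0$.

For $k=1,2$, we complete $g_{\xi,k}$ into a spinor $\hat g$ as in \eqref{spinor}. Then $\|\hat g-g_{\xi,k}\|=O(c^{-1}r^{-2})=o(1)$. As $r^2\ll l\ll r$, we get
$$\|(D_\gamma-E)\hat g\|=o(r^{-4})\,,\qquad E=c^2+r^{-4}\big(\tfrac12|\xi|^2-\phi_\infty(x)\big)\,.$$
Recall that $\mu=c^2-O(1)$ and $r^{-4}=o(c^2)$. By \eqref{scf} and the spectral theorem, $m_k(\xi)$ tends to $1$ if $|\xi|^2<2\phi_\infty(x)$, and to $0$ if $|\xi|^2>2\phi_\infty(x)$.

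The second bound in \eqref{planch} controls large $\xi$. So dominated convergence gives
$$r^6\int f^2\rho\ \to\ \frac{(2\phi_\infty(x))^{3/2}}{3\pi^2}\,.$$
As a function of $x$, the left-hand side is locally bounded, and it equals $\frac1{4\pi}\Delta_x\big(r^4\int f^2\phi\big)$. Moreover $r^4\int f^2\phi\to\phi_\infty(x)$ locally uniformly. Therefore
\begin{equation}\label{TFeq}
\Delta\phi_\infty=k_0\,\phi_\infty^{3/2}\quad\hbox{in }\R^3\setminus\{0\}\,,\qquad k_0=\frac{8\sqrt2}{3\pi}\,.
\end{equation}

{\it Step 3: identification of the limit.} The set of all solutions of \eqref{TFeq} that satisfy \eqref{twosided} is compact in $C^2_{\rm loc}$. It is invariant under the scalings $\psi\mapsto\lambda^4\psi(\lambda\,\cdot)$. So the supremum $a$ of $|x|^4\psi(x)$, over all such $\psi$ and all $x\neq0$, is attained. At a maximum point,
$$k_0a^{3/2}|x|^{-6}=\Delta\psi\leq\Delta(a|x|^{-4})=12a|x|^{-6}.$$
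Hence $a\leq(12/k_0)^2=81\pi^2/8$. The same argument gives the opposite bound for the infimum. Thus $\phi_\infty=\frac{81\pi^2}8|x|^{-4}$.

By Gauss' theorem and the $C^1_{\rm loc}$ convergence, for each $\lambda>0$,
$$r^3\big(Z-\tilde\rho(B(0,\lambda r))\big)\to\frac{81\pi^2}{2\lambda^3}\,.$$
Since $N-Z=O(1)$ and $1/c=o(r)$, we conclude that $r^3\int_{|x|>r}\rho\to81\pi^2/2$. The last assertion of Theorem \ref{radius} follows by taking $r_n=\lambda m_n^{-1/3}$ with arbitrary $\lambda>0$.\qed

\section{Application to ground states.}\label{sec:ground}

We first extend the Euler-Lagrange equation of \cite{Sere} to all subcritical charges, for $c$ large. We construct admissible curves by a fixed-point equation, which is a local variant of S\'er\'e's retraction. The gain comes from the Pauli principle, used through Schatten norms.

\begin{prop}\label{EL}
For every $\kappa<1$ there is $c'_\kappa$ such that, if $c\geq c'_\kappa$ and $\max(Z,q)\leq\kappa c$, then every nonzero minimizer $\gamma$ for $E_q$ is an Aufbau solution.
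\end{prop}

\begin{proof}
In this proof we take $1/c$ as the unit of length and $c^2$ as the unit of energy. Then $D=-i\alp\cdot\nabla+\beta$, and the mean-field operator is $A=D-\alpha V+\alpha W_\gamma$, with $\alpha=1/c$. We put $P^\pm=\1_{\R_\pm}(A)$. Constants depend only on $\kappa$.\medskip

{\it Step 1: a priori bounds.} By Hardy's inequality and $\|W_\gamma|p|^{-1}\|\leq2\tr\gamma$ (see \cite[Lemma 2.6]{Sere}), we have $\|A\psi\|\leq C\|D\psi\|$ on $H^1$. So $|A|\leq C|D|$. Lemma \ref{coercive} then gives $\||D|^{1/2}\psi\|\leq C\||A|^{-1/2}A\psi\|$ on the domain of $A$. Thus $|A|$ has form domain $H^{1/2}$, and
\begin{equation}\label{equiv}
C^{-1}|D|\leq|A|\leq C|D|\,.
\end{equation}
As in \cite{FLT}, the inequalities of Hardy-Littlewood-Sobolev, H\"older and Daubechies give $\tr(W_\gamma\gamma)\leq Cq^{2/3}\|\gamma\|_X$. Since $\gamma=P^+\gamma$ and the zero operator is admissible,
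$$0\geq\tr(|A|\gamma)-\tfrac\alpha2\tr(W_\gamma\gamma)-\tr\gamma\geq(C^{-1}-C\alpha^{1/3})\|\gamma\|_X-q\,.$$
So $\|\gamma\|_X\leq Cq$ when $\alpha$ is small.\medskip

{\it Step 2: a fixed-point equation.} For $\xi\in X$ one has $\|W_\xi\|\leq C\|\xi\|_X$. For $\xi$ small, let
$$P_\xi:=\1_{\R_+}(A+\alpha W_\xi)=P^+-\frac\alpha{2\pi}\int_\R(A+is)^{-1}W_\xi(A+\alpha W_\xi+is)^{-1}ds\,.$$
By \eqref{equiv}, $\||D|^{1/2}(A+is)^{-1}\|\leq C(1+|s|)^{-1/2}$. Expanding the last resolvent in a Neumann series, we see that $\xi\mapsto P_\xi$ is smooth, with values in the bounded operators on $H^{1/2}$.

Given $g\in\Gamma_{\leq q}$ with $g=P^+g$, we define a smooth $X$-valued map near $(0,0)\in\R\times X$ by
$$\Theta(t,\xi)=P_\xi\big(\gamma+t(g-\gamma)\big)P_\xi-\gamma\,.$$
It vanishes at $(0,0)$. Differentiating the identities $P_\xi^2=P_\xi$ and $[P_\xi,A+\alpha W_\xi]=0$, we find
$$\partial_\xi\Theta(0,0)\xi=Y\gamma+\gamma Y^*,\qquad Y=\alpha\int_0^\infty e^{-s|A|}P^-W_\xi P^+e^{-s|A|}\,ds\,.$$
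Indeed, $Y$ is the solution of $|A|Y+Y|A|=\alpha P^-W_\xi P^+$. We split $Y=Y_U-Y_K$ according to $W_\xi=U_\xi-K_\xi$.

On the Hilbert space $\sigma_2$, the left and right multiplications by $|A|$ are commuting positive operators. With \eqref{equiv} and Kato's inequality, this gives
$$\big\||A|^{1/2}Y_K\big\|_{\sigma_2}\leq\alpha\big\||A|^{-1/2}K_\xi\big\|_{\sigma_2}\leq C\alpha\big\||D|^{1/2}\xi\big\|_{\sigma_2}\leq C\alpha\|\xi\|_X\,.$$
For the direct term, Sobolev's inequalities give $\|U_\xi\|_{L^{12}}\leq C\|\rho_\xi\|_{L^{4/3}}\leq C\|\xi\|_X$. We recall the Kato-Seiler-Simon inequality $\|f_1(p)f_2(x)\|_{\sigma_{12}}\leq C\|f_1\|_{L^{12}}\|f_2\|_{L^{12}}$ \cite[Theorem 4.1]{Simon}. With $|D|^{2/3}\leq C|A|^{2/3}$, it gives $\||A|^{-1/3}U_\xi\|_{\sigma_{12}}\leq C\|\xi\|_X$. Since $\||A|^{5/6}e^{-s|A|}\|\leq Cs^{-5/6}e^{-s/C}$, we get
$$\big\||A|^{1/2}Y_U\big\|_{\sigma_{12}}\leq C\alpha\|\xi\|_X\,.$$
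Finally, $0\leq\gamma\leq1$ implies $\|\gamma^{1/2}\|_{\sigma_{12/5}}\leq q^{5/12}$. By H\"older's inequality,
$$\|Y\gamma+\gamma Y^*\|_X\leq C\big\||A|^{1/2}Y\gamma^{1/2}\big\|_{\sigma_2}\|\gamma\|_X^{1/2}\leq C\alpha\big(q^{1/2}+q^{11/12}\big)\|\xi\|_X\leq C\alpha^{1/12}\|\xi\|_X\,.$$

{\it Step 3: conclusion.} For $\alpha$ small, the implicit function theorem gives a $C^1$ curve $\xi(t)=\Theta(t,\xi(t))$ with $\xi(0)=0$. For small $t\geq0$, the operator
$$\gamma+\xi(t)=P_{\xi(t)}\big((1-t)\gamma+tg\big)P_{\xi(t)}$$
belongs to $\Gamma^+_{\leq q}$, because $P_{\xi(t)}$ is the positive spectral projector of its mean-field operator. The derivative $\xi'(0)$ differs from $g-\gamma$ only by blocks that are off-diagonal with respect to $P^\pm$. By minimality,
$$0\leq\tr\big((A-1)\xi'(0)\big)=\tr\big((A-1)(g-\gamma)\big)\,.$$
So $\gamma$ minimizes $\tr((A-1)g)$ among all $g\in\Gamma_{\leq q}$ with $g=P^+g$. Let $\mu$ be the $\lceil q\rceil$-th eigenvalue of $A$ in $(0,1)$ if it exists, and $\mu=1$ otherwise. The minimizers of this linear problem have the form $\1_{(0,\mu)}(A)+\delta$ with $0\leq\delta\leq\1_{\{\mu\}}(A)$. If $\delta=0$, we replace $\mu$ by the highest occupied level.
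\end{proof}

\begin{proof}[Proof of Theorem \ref{ground}]
The first item is Proposition \ref{EL}. The second follows from it and from Theorem \ref{main} if $c\geq c'_\kappa$, and it is trivial otherwise, since then $q\leq c'_\kappa$.

Let now $Z\leq c/7$. For $q\leq c/7$ a minimizer exists by \cite[Theorem 1.2]{Sere}, and its trace is at most $Z+C\,\cC$. So $E_q$ is constant beyond this value.

For $0<q\leq Z$, the same theorem provides a minimizer $\gamma_q$ of trace $q$, which is an Aufbau solution. Let $\mu_q$ be its Fermi level. We use the retraction $\theta$ constructed in \cite[Theorem 2.10, Proposition 2.11 and Corollary 2.12]{Sere} for the particle number $Z$. These results state that the $\gamma_q$ are bounded in $X$, and that $\theta$ is $C^1$, with bounded differential, on the intersections of $\Gamma_{\leq Z}$ with balls of a fixed radius around them. There, $\theta$ takes admissible values, fixes $\gamma_q$ and does not increase the trace. Moreover $\mathcal E\circ\theta$ and $\mathcal E$ have the same derivative at $\gamma_q$ in the directions that act within the positive spectral subspace of $D_{\gamma_q}$.

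The function $q\mapsto E_q$ is nonincreasing. The trial states $\theta(q'\gamma_q/q)$, for $q'<q$ close to $q$, show that it is locally Lipschitz on $(0,Z]$. Let $\psi$ be a normalized occupied orbital of level $\mu_q$. The trial states $\theta(\gamma_q-t|\psi\rangle\langle\psi|)$ give
$$E_{q-t}\leq E_q+(c^2-\mu_q)\,t+o(t)\qquad\hbox{as }t\to0^+.$$
By \eqref{fermi}, $-dE_q/dq\leq C(1+Z-q)^2$ almost everywhere. Integrating over $(Z-m,Z)$ completes the proof.
\end{proof}

\end{document}
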